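\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage,lmodern,amsmath,amssymb,amsthm,cite}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rk}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\vphi}{\varphi}
\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\mh}{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}
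\renewcommand{\Im}{\operatorname{Im}}

\title{The final state of spherically symmetric black holes\\ with a massive scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study the final state of spherically symmetric black holes for the Einstein--Maxwell--Klein--Gordon system with scalar mass $m>0$ and scalar charge $|q|\leq m$. The data have finite mass and arbitrary size. We prove that, along the event horizon, the scalar field tends to zero and the charge converges. Unless the limit is extremal, the whole exterior converges to a Reissner--Nordstr\"om exterior. In particular, every spherically symmetric Einstein--Klein--Gordon black hole settles down to Schwarzschild. No decay rate is known for this nonlinear problem. We work instead with flux, strong flux and bulk estimates at the borderline level of square integrability in time. These estimates also show that a Cauchy horizon forms whenever the final charge is nonzero and subextremal.
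\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{The Einstein--Maxwell--Klein--Gordon equations}
Fix $m>0$ and $q\in\mathbb R$. The unknowns are a Lorentzian $4$--manifold $(\mathcal M,\mathbf g)$, a real one-form $\mathbf A$ and a complex function $\phi$. With $\mathbf F=d\mathbf A$ and $D=\nabla+iq\mathbf A$, the equations are
\begin{equation}\label{EMKG}
\begin{gathered}
\mathbf{Ric}-\tfrac12\mathbf R\,\mathbf g=2\mathbf T,\qquad \nabla^\alpha\mathbf F_{\alpha\beta}=q\Im(\bar\phi D_\beta\phi),\qquad D^\alpha D_\alpha\phi=m^2\phi,\\
\mathbf T_{\alpha\beta}=\mathbf F_{\alpha\gamma}\mathbf F_\beta{}^\gamma-\tfrac14\mathbf g_{\alpha\beta}\mathbf F_{\gamma\de}\mathbf F^{\gamma\de}
+\Re(D_\alpha\phi\overline{D_\beta\phi})-\tfrac12\mathbf g_{\alpha\beta}\big(D^\gamma\phi\overline{D_\gamma\phi}+m^2|\phi|^2\big).
\end{gathered}
\end{equation}
The case $q=0$, $\mathbf A=0$ is the Einstein--Klein--Gordon system.

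We consider maximal future developments of smooth spherically symmetric data. Thus $\mathbf g=g+r^2d\sigma_{\mathbb S^2}$, where $g,r,\mathbf A,\phi$ are defined on a two-dimensional quotient $\QQ$. The Maxwell field is $Q/r^2$ times the area form of $g$, and $Q$ is called the charge. We write
\[
\mu:=g(\nabla r,\nabla r),\qquad \mh:=\tfrac r2(1-\mu),
\]
so that $\mh$ is the Hawking mass. The Reissner--Nordstr\"om black hole with horizon radius $r_+$ and charge $|Q|\leq r_+$ has
\begin{equation}\label{RN}
\phi=0,\qquad \mu=\mu_{RN}(r):=\frac{(r-r_+)(r-r_-)}{r^2},\qquad r_-:=\frac{Q^2}{r_+}.
\end{equation}
It is extremal if $|Q|=r_+$, and it is the Schwarzschild solution if $Q=0$. The final state problem asks whether every dynamical black hole approaches one of these solutions.

\subsection{Previous works on the final state}
For a massless neutral field the answer is classical. In 1987, Christodoulou \cite{Chr87} showed that a solution with positive final Bondi mass tends to Schwarzschild outside its horizon. In 2005, Dafermos--Rodnianski \cite{DR05} added a Maxwell field and proved Price's law for large data, assuming that the black hole is not extremal in the limit.

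Massive fields behave differently. They can stay gravitationally bound at a large distance for a long time, and their energy is not radiated to null infinity. Kommemi \cite{Kom13} described the possible Penrose diagrams for \eqref{EMKG}. Convergence to Reissner--Nordstr\"om is the first assertion of Conjecture~2 of Kehle--Van de Moortel \cite{KV}, which also predicts a tail of size $v^{-5/6}$ on the horizon. Pasqualotto--Shlapentokh-Rothman--Van de Moortel \cite{PSV} proved this rate for the linear equation on a fixed background, and they point out the nonlinear problem in \cite[Section~1.4]{PSV}.

There are perturbative results for neighboring models. They include Holzegel--Smulevici \cite{HS13} for Klein--Gordon fields near Schwarzschild--AdS, Angelopoulos--Kehle--Unger \cite{AKU} for massless neutral fields near extremality, and Tresoldi \cite{Tre} for massless Dirac fields. Massless charged fields on a fixed background were treated by Van de Moortel \cite{VdM22} and Gajic \cite{Gaj}. Static scalar hair was studied in \cite{Bek95,MB96,HSY}.

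The interior theory for \eqref{EMKG} takes the outcome of the exterior problem as a hypothesis. Its starting point is the following extension of the work of Dafermos \cite{Daf03}, which we recall informally and do not use.
\begin{thm}[Van de Moortel \cite{VdM18}]\label{VdM}
Suppose that the event horizon approaches a subextremal Reissner--Nordstr\"om horizon with nonzero charge, and that $|\phi|+|D_v\phi|\les v^{-s}$ on it for some $s>\frac12$. Then a Cauchy horizon emanates from timelike infinity.
\end{thm}

\subsection{Black hole exteriors}
\begin{df}\label{dfext}
A \emph{black hole exterior} is a region $\DD=[u_0,0]\times[0,\infty)$ in the interior of $\QQ$, in future-increasing null coordinates $(u,\underline u)$, with the following properties.
\begin{enumerate}
\item We have $r>0$ and $\pr_ur<0$ on $\DD$.
\item We have $r\to\infty$ along each outgoing ray $\{u=\mathrm{const}<0\}$, while $r$ is bounded on the \emph{event horizon} $\HH:=\{u=0\}$.
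\item The Hawking mass is bounded on $C:=\{u=u_0\}$.
\end{enumerate}
\end{df}
\begin{rk}
Consider asymptotically flat data with one end and no anti-trapped spheres. If the black hole region is nonempty, for instance if a trapped sphere forms, then the exterior near timelike infinity is such a region. See \cite[Theorem~1.1]{Kom13} and \cite{Daf05}. So Definition~\ref{dfext} covers all black holes formed in spherical collapse from such data.
\end{rk}

\subsection{Main results}
The first theorem is made precise in Theorem~\ref{mainth}.
\begin{thm}[Final state]\label{intro1}
Let $m>0$ and $|q|\leq m$, and let $\DD$ be a black hole exterior. Then $\HH$ is future geodesically complete, and along $\HH$
\[
\phi\to0,\qquad r\to r_+,\qquad Q\to Q_\infty,\qquad\text{where }|Q_\infty|\leq r_+.
\]
If $|Q_\infty|<r_+$, the solution converges, uniformly on the ingoing rays of $\DD$, to the Reissner--Nordstr\"om solution with parameters $(r_+,Q_\infty)$. In this case $\phi$ and $D\phi$ are square integrable in time on every region of bounded $r$.
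\end{thm}
The extremal case cannot occur when $Q\equiv0$. This gives the massive counterpart of \cite{Chr87}.
\begin{cor}
For every $m>0$, every black hole exterior of the spherically symmetric Einstein--Klein--Gordon system converges to a Schwarzschild exterior.
\end{cor}
The second theorem removes the decay hypothesis from Theorem~\ref{VdM}.
\begin{thm}[Cauchy horizon]\label{intro2}
In Theorem~\ref{intro1}, suppose that $0<|Q_\infty|<r_+$. Then $\QQ$ contains $[0,u_1]\times[0,\infty)$ for some $u_1>0$. For $0<u\leq u_1$, the outgoing ray labeled by $u$ has finite affine length, and $r$ has a positive limit $r_{CH}(u)$ along it. The function $r_{CH}$ is continuous and tends to $Q_\infty^2/r_+$ as $u\to0$.
\end{thm}
\begin{rk}
The table compares Theorem~\ref{intro1} with the closest asymptotically flat results.
\begin{center}
\begin{tabular}{llll}
\hline
Reference & Scalar field & Metric & Data\\
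\hline
Christodoulou \cite{Chr87} & $m=q=0$, $Q=0$ & dynamical & large\\
Dafermos--Rodnianski \cite{DR05} & $m=q=0$ & dynamical & large\\
Van de Moortel \cite{VdM22} & $m=0$, $|qQ|$ small & fixed & small\\
Pasqualotto et al.\ \cite{PSV} & $m>0$, $q=0$ & fixed & linear\\
Theorem~\ref{intro1} & $m>0$, $|q|\leq m$ & dynamical & large\\
\hline
\end{tabular}
\end{center}
We do not prove the pointwise rate conjectured in \cite{KV}, nor that $0<|Q_\infty|<r_+$ is generic. When $|Q_\infty|=r_+$ we obtain convergence along the horizon, but not in the whole exterior. When $|q|>m$ we still show that $\HH$ is complete and that all late-time limits are static, but we do not classify these limits.
\end{rk}

\subsection{Outline of the proof and main ingredients}
Our starting point is Shen's proof of the stability of Minkowski spacetime at the borderline decay rate \cite{Shen}. There, pointwise bounds lead to logarithmically divergent errors. Shen avoids them by distributing each product among a flux, a spacetime bulk and a \emph{strong flux}, in which the supremum along null rays is taken before integrating across them. Norms of the last kind were used earlier by Luk \cite{Luk18}.

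The borderline rate in our problem is $v^{-1/2}$, at which the area and the charge absorbed by the horizon can diverge logarithmically. We follow the idea of \cite{Shen} and never use a pointwise rate.

\subsubsection{Static limits}
Let $v$ be the logarithm of an affine parameter on $\HH$. The area theorem gives $D_v\phi\in L^2(dv)$ on $\HH$. With this time variable, the red-shift estimate of \cite{DR05} holds without any assumption on the surface gravity. It shows that every late-time limit is static. A limit need not be asymptotically flat or nondegenerate, so the usual no-hair theorems do not apply. We exclude hair by using only $\pr_ur\leq0$ and the inequality $\sqrt\mu+|Q|/r<1$. This is a spherically symmetric form of the mass--charge inequality of Gibbons--Hull \cite{GH82}, see also Reall \cite{Rea24}, and it is the reason for the condition $|q|\leq m$.

\subsubsection{Strong flux and bulk estimates}
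The charge could still drift, because the area theorem does not control $\int_\HH|\phi|^2$. We bound a strong flux and a bulk in terms of this integral. The bulk estimate is a Carleman estimate of the type used for long-range potentials \cite{Bur02,Dat14}. Its multiplier is $\nabla r/\mu$, for which the dangerous terms that are quartic in $\phi$ cancel. Its weight decays subexponentially. We then test the equation against an exponentially decaying static solution, which exists because $m>0$. This expresses $\phi|_\HH$ as a time derivative plus a small multiple of the strong flux and the bulk, and the estimate closes.

\subsubsection{The interior}
Near the Cauchy horizon, the main error in the logarithm of the null lapse is $\iint|D_U\phi||D_V\phi|$. On a characteristic triangle of size $\ell$, it is bounded by a product of two strong fluxes, and hence by $C\ep^2\ell$. This is small compared with the blue-shift term, which is comparable to $-\ell$.

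\subsection{Structure of the paper}
Section~\ref{sec2} fixes the gauge and lists the equations. Section~\ref{sec3} reduces the main theorem to four intermediate theorems, which are proved in Sections~\ref{sec4}--\ref{sec7}. Section~\ref{sec8} proves Theorem~\ref{intro2}.

\section{Preliminaries}\label{sec2}
\subsection{Geometric set-up}
Choose an affine parameter on $\HH$ equal to $1$ at $\underline u=0$, and call its logarithm $v\in[0,v_*)$. Extend $v$ to be constant on ingoing rays. Define $\rho$ by $\rho|_\HH=0$ and $g(\nabla v,\nabla\rho)=1$. Then $\rho$ is an affine parameter on ingoing rays, it is positive in the exterior, and
\[
g=-f\,dv^2+2\,dv\,d\rho,\qquad f|_\HH=0,\qquad \pr_\rho f|_\HH=2.
\]
We choose the electromagnetic gauge $\mathbf A=A\,dv$ with $A|_\HH=0$. A prime on an unknown denotes $\pr_\rho$. The outgoing rays are the integral curves of $L:=\pr_v+\frac12f\pr_\rho$, and $D_L=L+iqA$. Set
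\[
\nu:=r',\qquad\la:=Lr,\qquad Y:=r\phi',\qquad X:=rD_L\phi,\qquad\xi:=X|_\HH,\qquad\psi:=r\phi,
\]
and
\[
S:=1-\frac{Q^2}{r^2}-m^2r^2|\phi|^2,\qquad K:=\frac{S-\mu}{2r}.
\]
A subscript $\HH$ denotes restriction to $\HH$. We have $\mu=2\la\nu$. Where $\nu>0$, the metric in the coordinates $(v,r)$ is
\begin{equation}\label{gvr}
g=-\mu\nu^{-2}dv^2+2\nu^{-1}dv\,dr.
\end{equation}

\subsection{Null structure equations}
We use the standard spherical reduction of \eqref{EMKG}, see \cite{Kom13}. On $(\QQ,g)$ it gives
\begin{align}
\nabla_a\nabla_br&=Kg_{ab}-r\Big(\Re(D_a\phi\overline{D_b\phi})-\tfrac12g_{ab}D^c\phi\overline{D_c\phi}\Big),\label{hess}\\
D^aD_a\psi&=\big(m^2+2K/r\big)\psi.\label{wave}
\end{align}
In our gauge, the equations along ingoing rays are
\begin{gather}
\phi'=\frac Yr,\quad r'=\nu,\quad\nu'=-\frac{|Y|^2}r,\quad(r\la)'=\frac S2,\quad Q'=-qr\Im(\bar\phi Y),\quad A'=\frac Q{r^2},\label{inZ}\\
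X'=-\frac\la rY+\frac12\Big(m^2r+\frac{iqQ}r\Big)\phi,\qquad f''=\frac{2(2\la\nu-1)}{r^2}+\frac{4Q^2}{r^4}-\frac4{r^2}\Re(X\overline Y).\label{inX}
\end{gather}
The equations along outgoing rays are
\begin{gather}
D_LY+\tfrac12f'Y=\NN,\qquad\NN:=-\frac\nu rX+\frac12\Big(m^2r-\frac{iqQ}r\Big)\phi,\label{outY}\\
L\la-\tfrac12f'\la=-\frac{|X|^2}r,\qquad L(r\nu)+\tfrac12f'r\nu=\frac S2,\qquad LQ=qr\Im(\bar\phi X).\label{outZ}
\end{gather}
It follows that
\begin{equation}\label{mass}
\mh'=\la|Y|^2+\tfrac12\nu(1-S),\qquad L\mh=\nu|X|^2+\tfrac12\la(1-S).
\end{equation}
We write $Z:=(\phi,r,\nu,\la,Q,A)$. Then \eqref{inZ} is an ordinary differential equation $Z'=G(Z,Y)$, with $G$ smooth on $\{r>0\}$.

On $\DD$ we have $\nu>0$. By \eqref{outZ}, the inequality $\la\leq0$ propagates along outgoing rays. Since $r\to\infty$ on the exterior rays, we conclude that $\la\geq0$ on $\DD$. Hence $r_\HH$ increases to a limit $r_+$, and \eqref{mass} gives $\mh\leq M_0:=\sup_C\mh$ on $\DD$.

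\subsection{Static profiles}
\begin{df}
The \emph{static profile} with parameters $(\phi_0,Q_0)\in\mathbb C\times\mathbb R$ is the $v$--independent solution $(Z_*,X_*,Y_*,f_*)$ of \eqref{inZ}--\eqref{outY} for which $Y_*$ is continuous and
\[
Z_*(0)=(\phi_0,r_+,\nu_0,0,Q_0,0),\qquad X_*(0)=f_*(0)=0,\qquad f_*'(0)=2.
\]
Here $2r_+\nu_0:=1-Q_0^2/r_+^2-m^2r_+^2|\phi_0|^2$, and $\la_*$ and $X_*$ are treated as independent unknowns. The profile is defined on the maximal interval $J=(\rho_-,\rho_+)\ni0$ on which it exists, $r_*>0$, and $f_*$ vanishes only at $0$.
\end{df}
To see that the profile exists and is unique, write \eqref{outY} as
\[
Y_*(\rho)=\frac2{f_*(\rho)}\int_0^\rho(\NN_*-iqA_*Y_*),
\]
where $Z_*,X_*,f_*$ are computed from $Y_*$ by \eqref{inZ}--\eqref{inX}. Consider the ball $\{|Y_*|\leq B\}$ in $C([-\de,\de])$. On it, $Z_*$, $X_*$ and $f_*/\rho$ differ from their values at $0$ by $O_B(\de)$, and they depend on $Y_*$ with Lipschitz constant $O_B(\de)$. So the right-hand side is a contraction of the ball when $B$ is large and $\de\leq\de(B)$, uniformly for bounded parameters. Away from $\rho=0$ the system is a regular ordinary differential equation. By \eqref{outY}, $\rho Y_*'$ is bounded near $0$.

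If $\phi_0=0$ and $|Q_0|<r_+$, the profile is the solution \eqref{RN} with charge $Q_0$:
\begin{equation}\label{RNprofile}
\begin{gathered}
\phi_*=X_*=Y_*=0,\qquad r_*=r_++\nu_0\rho,\qquad J=\{r_*>r_-\},\\
\la_*=\frac{\mu_{RN}(r_*)}{2\nu_0},\qquad f_*=\frac{\mu_{RN}(r_*)}{\nu_0^2},\qquad A_*=\frac{Q_0}{\nu_0}\Big(\frac1{r_+}-\frac1{r_*}\Big).
\end{gathered}
\end{equation}

\subsection{The extension principle}
The following result is needed only inside the black hole.
\begin{prop}[Generalized extension principle, Kommemi \cite{Kom13}]\label{extension}
Suppose that a compact characteristic rectangle, with its future vertex $p$ removed, is contained in $\QQ$. If it has finite spacetime volume, and $r$ is bounded above and below on it by positive constants, then $p\in\QQ$.
\end{prop}

\section{Main theorem}\label{sec3}
\subsection{Main norms}
For an interval $I$ of times and a compact interval $J'\ni0$ of values of $\rho$, we define the horizon flux and the strong flux by
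\[
\FF_\HH(I):=\int_I|\phi_\HH|^2dv,\qquad\FF_{J'}(I):=\int_I\sup_{\rho\in J'}\big(|\phi|^2+|X|^2+|Y|^2\big)dv.
\]
Implicit constants may depend on the solution, but not on $v$ or $I$.

\subsection{Main theorem}
\begin{thm}\label{mainth}
Let $m>0$ and $|q|\leq m$, and let $\DD$ be a black hole exterior. Then $v_*=\infty$, $\phi_\HH\to0$, and $Q_\HH$ has a limit $Q_\infty\in[-r_+,r_+]$.

Suppose that $|Q_\infty|<r_+$, and let $\mu_{RN},\nu_0,J$ be as in \eqref{RNprofile} with $Q_0=Q_\infty$. Then
\begin{equation}\label{conv}
\lim_{w\to\infty}\ \sup_{\DD\cap\{v=w\}}\Big(|\phi|+|\mu-\mu_{RN}(r)|+|\nu-\nu_0|+\frac{|Q-Q_\infty|}r\Big)=0.
\end{equation}
Moreover, let $J'\subset J$ be a compact interval containing $0$. For large $v_0$ the solution exists on $[v_0,\infty)\times J'$, we have $(Z,Y)\to(Z_*,0)$ uniformly on $J'$ as $v\to\infty$, and
\begin{equation}\label{ILED}
\FF_{J'}([v_0,\infty))<\infty.
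\end{equation}
\end{thm}
By \eqref{gvr}, the limit \eqref{conv} says that the metric converges to Reissner--Nordstr\"om in the Eddington--Finkelstein coordinates $(v/\nu_0,r)$.

\subsection{Main intermediate results}
The first two theorems hold for all $m>0$ and $q\in\mathbb R$.
\begin{thm}\label{M1}
We have $v_*=\infty$. On $\HH$, the quantities $Z$ and $1/r$ are bounded, $\la\in L^1(dv)$, $\la\to0$, and $\xi\in L^2(dv)$.
\end{thm}
\begin{thm}\label{M2}
Suppose that $v_n\to\infty$ and $(\phi_\HH,Q_\HH)(v_n)\to(\phi_0,Q_0)$. Consider the corresponding static profile.
\begin{enumerate}
\item We have $(Z,Y)(v_n+v,\rho)\to(Z_*,Y_*)(\rho)$ locally uniformly on $\mathbb R\times J$.
\item For each compact $J'\subset J$ there are $T>0$ and a compact $J''\subset J$, independent of the sequence, with the following property. For large $n$, the outgoing rays through $(v_n-T,\pm\de/2)$ stay in $\{\rho\in J''\}$ until time $v_n$, when they enclose $\{v_n\}\times J'$. Here $\de$ is the constant of Proposition~\ref{strip}.
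\item The profile satisfies $\la_*=\frac12f_*\nu_*$ and $X_*=iqA_*r_*\phi_*+\frac12f_*Y_*$. Moreover, $\nu_*\geq0$ on $[0,\rho_+)$.
\end{enumerate}
\end{thm}
\begin{thm}\label{M3}
Let $|q|\leq m$. A static profile with the properties in Theorem~\ref{M2}(3) has $\phi_0=0$ and $|Q_0|\leq r_+$.
\end{thm}
\begin{thm}\label{M4}
Let $|q|\leq m$. Suppose that $\phi_\HH\to0$ and that $Q_\HH$ has a limit point $Q_0\in(-r_+,r_+)$ as $v\to\infty$. Then $\FF_\HH([0,\infty))<\infty$, $Q_\HH\to Q_0$, and \eqref{ILED} holds.
\end{thm}

\subsection{Proof of the main theorem}
By Theorem~\ref{M1}, $(\phi_\HH,Q_\HH)$ is bounded. By Theorems~\ref{M2} and~\ref{M3}, all its limit points satisfy $\phi_0=0$ and $|Q_0|\leq r_+$. Hence $\phi_\HH\to0$. If $|Q_\HH|\to r_+$, then $Q_\HH$ converges by continuity. Otherwise Theorem~\ref{M4} applies, and $Q_\HH$ converges to a subextremal value.

In the second case, Theorem~\ref{M2} holds for every sequence $v_n\to\infty$ with the same profile. This gives the convergence on $J'$, and it gives \eqref{conv} on $\{r\leq R_1\}$ for each $R_1$. On $\{r\geq R_1\}$, Lemma~\ref{far} below bounds the upper limit in \eqref{conv} by $C/R_1$. Letting $R_1\to\infty$ proves Theorem~\ref{mainth}.

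\section{Red-shift estimates (Theorem \ref{M1})}\label{sec4}
\subsection{Estimates on the event horizon}
On $\HH$, equations \eqref{outZ} become
\begin{equation}\label{onH}
\pr_v\la=\la-\frac{|\xi|^2}r,\qquad\pr_v(r\nu)+r\nu=\frac S2,\qquad\pr_vQ=qr\Im(\bar\phi\xi),\qquad\text{while }\pr_v\phi=\frac\xi r.
\end{equation}
Since $r$ is nondecreasing and bounded, $\la=\pr_vr$ is nonnegative and integrable. Integrating the first equation gives
\[
\la(v)+\int_0^v\frac{|\xi|^2}r=\la(0)+r(v)-r(0).
\]
Thus $\xi\in L^2$, and $\la$ has a limit, which is zero if $v_*=\infty$.

Since $r\nu>0$ and $S\leq1$, the second equation shows that $\nu$ is bounded and that
\[
\int_0^ve^{w-v}\big(Q^2+|\phi|^2\big)(w)\,dw\les1.
\]
So $Q$ and $\phi$ are uniformly bounded in $L^2$ on unit intervals. The last two equations in \eqref{onH} then bound first $\phi$ and then $Q$ pointwise. Hence $Z$ and $1/r$ are bounded on $\HH$.

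Let $\rho_C(v)>0$ be the value of $\rho$ on $C$. We have $\nu\leq\nu_\HH\les1$ on $\DD$, and $r\to\infty$ on $C$. Therefore $\rho_C(v)\to\infty$ as $v\to v_*$.

\subsection{Estimates near the event horizon}
For small $\de>0$, let $\cS$ be the set of points $p\in\QQ$ with $0\leq v(p)<v_*$ such that $|\rho|\leq\de$ on the outgoing ray from $\{v=0\}$ to $p$. Outgoing rays do not cross. So if $p\in\cS$, then $\cS$ contains the region between this ray and $\HH$.
\begin{prop}\label{strip}
Let $B$ be large and $\de\leq\de(B)$. On $\cS$ we have $|Y|\leq B$, and $Z$ and $1/r$ are bounded independently of $B$ and $\de$. Along each outgoing ray in $\cS$,
\begin{equation}\label{damp}
\exp\Big(-\frac12\int_w^vf'\Big)\leq2e^{-(v-w)/2},\qquad w\leq v.
\end{equation}
Moreover, $v_*=\infty$, and $\cS$ contains $[0,\infty)\times[-\de/2,\de/2]$.
\end{prop}
\begin{proof}
Fix a ray in $\cS$. Assume that $|Y|\leq B$ between this ray and $\HH$ up to some time. For $\de\leq\de(B)$, equations \eqref{inZ} give $|Z-Z_\HH|\leq r_\HH(0)/2$. Then \eqref{inX} gives, with constants independent of $B$,
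\[
|X|+|\NN|\les1+|\xi|,\qquad\Big|\frac{f'}2-1\Big|+\Big|\frac f{2\rho}-1\Big|\leq CB\de(1+|\xi|).
\]
We have $\int_w^v|\xi|\leq v-w+\|\xi\|_{L^2}^2$. So for small $\de$, the integral of the last expression over $[w,v]$ is at most $\frac12(v-w)+\log2$. This proves \eqref{damp}. Integrating \eqref{outY} along outgoing rays, we find
\[
|Y|\les1+\int_0^ve^{-(v-w)/2}\big(1+|\xi(w)|\big)dw\les1.
\]
This improves the assumption if $B$ is large. By continuity, the bounds hold on $\cS$.

Since $L\rho=f/2$, each ray in $\cS$ other than $\HH$ satisfies
\begin{equation}\label{rays}
\tfrac12e^{(v-w)/2}\leq\rho(v)/\rho(w)\leq2e^{3(v-w)/2},\qquad w\leq v.
\end{equation}
If $v_*$ were finite, the upper bound would keep the exterior rays close to $\HH$ in $\cS$ for all time. Then $r$ would be bounded on them, contrary to Definition~\ref{dfext}. Hence $v_*=\infty$.

Finally, fix $v_1$. Move the ray away from $\HH$, on either side, until $\max_{[0,v_1]}|\rho|$ first reaches $\de$. On the interior side, Proposition~\ref{extension} shows that these rays stay in $\QQ$, since the area element of $g$ is $dv\,d\rho$. By the lower bound in \eqref{rays}, the last ray has $|\rho(v_1)|\geq\de/2$. This proves the inclusion.
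\end{proof}
This proves Theorem~\ref{M1}. We now fix $B$ so large that the static profiles associated with limit points of $(\phi_\HH,Q_\HH)$ also satisfy $|Y_*|\leq B$ on $[-\de,\de]$. We fix $\de$ small enough for the two absorption arguments in Sections~\ref{sec5} and~\ref{ssecflux}.

\section{Static limits (Theorem \ref{M2})}\label{sec5}
By \eqref{onH} and Theorem~\ref{M1}, the functions $(\phi,r,\la,Q)(v_n+\cdot\,,0)$ converge locally uniformly to the constant $(\phi_0,r_+,0,Q_0)$. Integrating the damped equation for $r\nu$ then gives $\nu(v_n+\cdot\,,0)\to\nu_0$ locally uniformly. In particular, the hypothesis of the theorem is preserved under bounded shifts of $v_n$, and
\begin{equation}\label{dsmall}
d(v):=|Z_\HH(v)-Z_*(0)|+|\xi(v)|\qquad\text{satisfies}\qquad\int_{|v-v_n|\leq T}d^2\,dv\to0\quad\text{for every }T.
\end{equation}

Set $W:=Y-Y_*$. Subtracting the two versions of \eqref{outY} gives
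\[
D_LW+\tfrac12f'W=\NN-\NN_*-\tfrac12(f-f_*)Y_*'-\big(\tfrac12(f'-f_*')+iq(A-A_*)\big)Y_*.
\]
Consider an ingoing segment from $(v,0)$ to $(v,\rho)$, and let $\overline W$ be the supremum of $|W|$ on it. Assume one of the following:
\begin{itemize}
\item the segment lies in $\cS$;
\item $\rho$ lies in a fixed compact subset of $J$, and $\overline W+|Z_\HH-Z_*(0)|$ is sufficiently small.
\end{itemize}
Gr\"onwall's inequality for \eqref{inZ}, followed by integration of \eqref{inX}, gives
\begin{equation}\label{odediff}
\begin{aligned}
|Z-Z_*|&\les|\rho|\overline W+|Z_\HH-Z_*(0)|,\\
|X-X_*|+|f'-f_*'|+|\rho|^{-1}|f-f_*|&\les|\rho|\overline W+d.
\end{aligned}
\end{equation}
Since $\rho Y_*'$ is bounded, we obtain
\begin{equation}\label{Weq}
\big|D_LW+\tfrac12f'W\big|\les|\rho|\overline W+d.
\end{equation}
In the first case the constants do not depend on $\de$.

\paragraph{Step 1. Convergence near the horizon.}
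Define
\[
\omega_0:=\sup_T\ \limsup_{n\to\infty}\ \sup_{\cS\cap\{|v-v_n|\leq T\}}|W|\leq2B.
\]
Integrate \eqref{Weq} along outgoing rays over a time interval of length $T'$, and use \eqref{damp} and \eqref{dsmall}. This gives $\omega_0\leq4Be^{-T'/2}+C\de\,\omega_0$. As $T'$ is arbitrary and $\de$ is small, $\omega_0=0$.

\paragraph{Step 2. Convergence away from the horizon.}
Let $\de/2<\rho_1<\rho_2<\rho_3<\rho_+$. Since $f_*>0$ on $(0,\rho_+)$, the solution of $d\rho/dv=f_*/2$ travels from $\de/2$ to $\rho_2$ in a finite time $T$. Let $\gamma_n$ be the outgoing ray through $(v_n-T,\de/2)$. Let $W_n(v)$ be the supremum of $|W|$ between $\HH$ and $\gamma_n$ at time $v$. By Step~1, $W_n(v_n-T)\to0$.

As long as $v\leq v_n$, $W_n$ is small and $\rho\leq\rho_3$ on $\gamma_n$, we have $|f'|\les1+|\xi|$. So \eqref{Weq} gives
\[
W_n(v)\leq W_n(v_n-T)+C\int_{v_n-T}^v\big((1+|\xi|)W_n+d\big).
\]
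Hence $W_n\to0$ uniformly. By \eqref{odediff}, $\gamma_n$ then converges uniformly to the static ray. So for large $n$, both conditions persist until $v=v_n$, and at that time $\gamma_n$ has passed $\rho_1$. The region considered lies in $\DD$ because $\rho_C\to\infty$.

The same argument applies on $(\rho_-,0)$, where $f_*<0$. There, Proposition~\ref{extension} ensures that the solution exists as long as the bounds hold. This proves (2), and it proves $(Z,Y)(v_n,\cdot)\to(Z_*,Y_*)$ locally uniformly on $J$. Applying this to bounded shifts of $v_n$ proves (1).

\paragraph{Step 3. The remaining relations.}
By definition,
\[
\la=\pr_vr+\tfrac12f\nu,\qquad X/r=\pr_v\phi+iqA\phi+\tfrac12fY/r.
\]
Integrate over $v\in[v_n,v_n+1]$ at fixed $\rho$, and pass to the limit using (1) and \eqref{odediff}. The terms with $\pr_v$ disappear, which gives the identities in (3). Finally, $\nu_*\geq0$ on $[0,\rho_+)$ because $\nu>0$ on $\DD$. This proves Theorem~\ref{M2}.

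\section{Absence of hair (Theorem \ref{M3})}\label{sec6}
We drop the stars in this section. It suffices to show that $\phi_0=0$, since $\nu_0\geq0$ then gives $|Q_0|\leq r_+$. Suppose that $\phi_0\neq0$.

\subsection{The static equations}
Write $\phi=e^{-i\theta}\vphi$, where $\theta'=qA/f$ and $\vphi(0)=|\phi_0|$. Note that $A/f$ is bounded near $0$. Inserting the identities of Theorem~\ref{M2}(3) into the equation for $X'$ gives
\begin{equation}\label{s1}
(r^2f\vphi')'=r^2\big(m^2-q^2A^2/f\big)\vphi.
\end{equation}
Since $\vphi'$ is bounded near $0$, this is equivalent to a Volterra equation with real coefficients. So $\vphi$ is real. The other equations become
\begin{gather}
\nu'=-r\Big(\vphi'^2+\frac{q^2A^2\vphi^2}{f^2}\Big),\qquad(rf\nu)'=S,\qquad A'=\frac Q{r^2},\qquad Q'=\frac{q^2r^2A\vphi^2}f,\label{s2}\\
f''=\frac{2(\mu-1)}{r^2}+\frac{4Q^2}{r^4}+\frac{2q^2A^2\vphi^2}f-2f\vphi'^2,\qquad\mu=f\nu^2.\label{s3}
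\end{gather}
With $E:=f\vphi'^2+(m^2+q^2A^2/f)\vphi^2$, the first two equations in \eqref{s2} imply
\begin{align}
(r\mu)'&=\nu\big(1-Q^2/r^2-r^2E\big),\label{s4}\\
r\nu f'&=1-\mu-Q^2/r^2+r^2f\vphi'^2+r^2\big(q^2A^2/f-m^2\big)\vphi^2.\label{s5}
\end{align}

\subsection{The mass--charge inequality}
\begin{lem}\label{BPS}
On $(0,\rho_+)$ we have $\sqrt\mu+|Q|/r<1$ and $q^2A^2<m^2f$. Moreover, $r^2f\vphi'$ is positive and increasing.
\end{lem}
\begin{proof}
By \eqref{s1}, $\vphi'(0)=m^2|\phi_0|/2>0$, so $\nu'(0)<0$. Since $\nu\geq0$, this forces $\nu_0>0$, and hence $|Q_0|<r_+$.

Let $P_\pm:=\sqrt f\,\nu\pm Q/r=\sqrt\mu\pm Q/r$. From \eqref{s2},
\[
2r\sqrt f\,P_\pm'=1-P_\pm^2-r^2\Big(E\mp\frac{2q^2A\vphi^2}{\sqrt f}\Big)\leq1-P_\pm^2.
\]
Here we used $|q|\leq m$, which gives $2q^2|A|/\sqrt f\leq m^2+q^2A^2/f$. We have $P_\pm(0)<1$, and $f^{-1/2}$ is integrable near $0$. So Gr\"onwall's inequality for $1-P_\pm$ gives $P_\pm<1$.

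The function $f-q^2A^2/m^2$ is positive for small $\rho>0$. At a first zero, \eqref{s5} would give
\[
r\nu\Big(f-\frac{q^2A^2}{m^2}\Big)'\geq1-\mu-\frac{Q^2}{r^2}-2\frac{|q|}m\sqrt\mu\,\frac{|Q|}r\geq1-\Big(\sqrt\mu+\frac{|Q|}r\Big)^2>0.
\]
This is impossible, because $\nu\geq0$ and the derivative at a first zero is nonpositive. The last assertion now follows from \eqref{s1}.
\end{proof}

\subsection{Proof of Theorem \ref{M3}}
By Lemma~\ref{BPS}, $\vphi\geq|\phi_0|$. So \eqref{s4} gives
\[
0\leq r\mu\leq\int_{r_+}^r\big(1-m^2|\phi_0|^2s^2\big)ds.
\]
Hence $r$ is bounded on $[0,\rho_+)$, and so is $Q$. By \eqref{s3} and Lemma~\ref{BPS},
\begin{equation}\label{s6}
f''=O(1+\vphi^2)-2f\vphi'^2.
\end{equation}

Suppose first that $\rho_+<\infty$. Since $\nu\geq0$, the equation for $\nu'$ gives $\vphi'\in L^2(0,\rho_+)$, so $\vphi$ is bounded. By \eqref{s6}, $f$ is bounded, and then $f''\in L^1$. Thus $f$ is Lipschitz. Near $\rho_+$, the function $r^2f\vphi'$ lies between two positive constants, so $1/f\in L^2$ there. Therefore $f$ has a positive limit at $\rho_+$. All the unknowns are then bounded, and the profile extends past $\rho_+$. This is a contradiction.

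Suppose now that $\rho_+=\infty$. We have $rf\nu\geq0$ and $(rf\nu)'\leq1-m^2r_+^2\vphi^2$, so the increasing function $\vphi$ is bounded. By \eqref{s6}, $f\les1+\rho^2$. If $qQ_0\neq0$, then \eqref{s2} shows that $A$ and $Q$ have the sign of $Q_0$ and that $|A|\gtrsim\rho$. Hence $|Q|'\gtrsim1/\rho$ for large $\rho$, which contradicts the boundedness of $Q$. If $qQ_0=0$, then $qA\equiv0$ by \eqref{s2}. Now \eqref{s1} gives $r^2f\vphi'\gtrsim\rho$, so $\vphi'\gtrsim1/\rho$ for large $\rho$. This contradicts the boundedness of $\vphi$ and proves Theorem~\ref{M3}.

\section{Flux and bulk estimates (Theorem \ref{M4})}\label{sec7}
We assume the hypotheses of Theorem~\ref{M4}. Stars now refer to the profile \eqref{RNprofile}. We call an interval $I=[v_0,v_1]$ \emph{$\eta$--admissible} if $v_0\geq1/\eta$ and $|Q_\HH-Q_0|\leq\eta$ on $I$. Implicit constants do not depend on $\eta$. We write $o(1)$ for quantities that tend to zero with $\eta$, uniformly over admissible intervals.

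If $v_n$ belongs to an $\eta_n$--admissible interval and $\eta_n\to0$, then Theorem~\ref{M2} applies to $v_n$. Arguing by contradiction, we deduce that for each $T$ and each compact $J'\subset J$,
\begin{equation}\label{close}
|Z-Z_*|+|Y|=o(1)\qquad\text{for }\operatorname{dist}(v,I)\leq T,\quad\rho\in J'.
\end{equation}
In the same way, Theorem~\ref{M2}(2) holds with any $v\in I$ in place of $v_n$, once $\eta$ is small depending on $J'$.

\subsection{Estimates for the strong flux}\label{ssecflux}
\begin{prop}\label{strong}
Let $J'\subset J$ be a compact interval containing $0$. If $\eta$ is small and $I$ is admissible, then
\[
\FF_{J'}(I)\les_{J'}1+\FF_\HH(I).
\]
\end{prop}
\begin{proof}
Set $h:=|\phi_\HH|+|\xi|$, and let $y(v)$ be the supremum of $|Y|$ on $\cS$ at time $v$. The equations for $\phi'$ and $X'$ give $|\NN|\les h+\de y$ on $\cS$. By \eqref{outY} and \eqref{damp},
\[
y(v)\les e^{-(v-v_0)/2}+\int_{v_0}^ve^{-(v-w)/2}(h+\de y)(w)\,dw.
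\]
By Young's inequality and the smallness of $\de$, we obtain $\|y\|_{L^2(I)}\les1+\|h\|_{L^2(I)}$.

Fix $v\in I$, and consider the two rays of Theorem~\ref{M2}(2). For $w\in[v-T,v]$, let $\tilde y(w)$ be the supremum of $|Y|$ between them. By \eqref{close}, \eqref{inZ} and \eqref{inX}, in this region
\[
|\phi|+|X|+|\NN|\les h+\tilde y,\qquad|f'|\les1+|\xi|.
\]
Gr\"onwall's inequality for \eqref{outY} gives
\[
\sup_{J'}\big(|\phi|+|X|+|Y|\big)(v,\cdot)\les h(v)+y(v-T)+\int_{v-T}^vh.
\]
Square this and integrate over $I$. The times in $[v_0-T,v_0]$ contribute $O(1)$, and $\xi\in L^2$. The proposition follows.
\end{proof}

\subsection{Bulk estimates}
Set $R_0:=4M_0$, and let $\pr_r:=\nu^{-1}\pr_\rho$ be the derivative along ingoing rays.
\begin{lem}\label{far}
For large $v$, on the part of the ingoing ray in $\DD\cap\{r\geq R_0\}$ we have
\[
0\leq\mh\leq M_0,\qquad\tfrac12\leq\mu\leq1,\qquad\int r^2\big(|\phi|^2+|\pr_r\phi|^2\big)dr\les1,\qquad r|\phi|+|Q|\les1.
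\]
For $R_1\geq R_0$, the oscillation of $\log\nu$ on the part $\{r\geq R_1\}$ is $O(1/R_1)$.
\end{lem}
\begin{proof}
Since $\mu_\HH=2\la_\HH\nu_\HH\to0$, we have $\mh_\HH\to r_+/2$. By \eqref{mass}, this gives $R_0\geq2r_+$ and the first two bounds. Next,
\[
2\pr_r\mh=r^2\mu|\pr_r\phi|^2+m^2r^2|\phi|^2+Q^2/r^2.
\]
This gives the integral bound, and it shows that $|Q|\les1$ at some point with $R_0\leq r\leq R_0+1$. The one-dimensional Sobolev inequality bounds $r|\phi|$. The remaining claims follow from $\pr_rQ=-qr^2\Im(\bar\phi\,\pr_r\phi)$ and $\pr_r\log\nu=-r|\pr_r\phi|^2$.
\end{proof}
Together with \eqref{close}, the lemma shows that for $v\in I$ we have $\nu\simeq1$ on $\DD$, and $\la\simeq1$ on $\DD\cap\{r\geq R_0\}$. For $R\geq R_0$, define on the exterior part of each ingoing ray
\[
\EE(v):=\sup_{r\leq R}\big(|\psi|^2+|\pr_r\psi|^2\big)+\int_{r\geq R}e^{-3r^{3/4}}\big(|\psi|^2+|\pr_r\psi|^2\big)dr.
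\]
\begin{prop}\label{bulk}
There is $R$ such that, if $\eta$ is small and $I$ is admissible, then $\EE\les1$ on $I$ and
\[
\int_I\EE\,dv\les1+\FF_\HH(I).
\]
\end{prop}
\begin{proof}
The pointwise bound follows from \eqref{close} and Lemma~\ref{far}. Proposition~\ref{strong} controls the integral of the first term of $\EE$. For the second term we work in $\DD\cap\{v\in I,\ r\geq R\}$. Until $R$ is fixed, the constants do not depend on it.

Let $e_1:=\nabla r/\sqrt\mu$, let $e_0$ be its future unit normal, and write $D_j:=D_{e_j}$. Then $e_0r=0$. We write $|D\chi|^2:=|D_0\chi|^2+|D_1\chi|^2$. By Lemma~\ref{far},
\begin{equation}\label{Ksplit}
K=K_0-\tfrac12m^2r|\phi|^2,\qquad K_0:=\frac{\mh}{r^2}-\frac{Q^2}{2r^3}=O(r^{-2}),\qquad r|\phi|^2=O(r^{-1}).
\end{equation}

\paragraph{Step 1. The conjugated equation.}
Set $\chi:=e^{-\frac43r^{3/4}}\psi$ and $n:=\nabla r/\mu$. Since $\Box_gr=2K$, equation \eqref{wave} gives
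\begin{equation}\label{conj}
(D^aD_a-m^2)\chi=-2r^{-1/4}\mu D_n\chi-r^{-1/2}\mu\chi+O(r^{-5/4})\chi.
\end{equation}
Define
\[
T_{ab}:=\Re(D_a\chi\overline{D_b\chi})-\tfrac12g_{ab}\big(D^c\chi\overline{D_c\chi}+m^2|\chi|^2\big).
\]
The curvature of $D$ has size $|qQ|r^{-2}$. Therefore
\begin{equation}\label{divT}
2n^b\nabla^aT_{ab}=-4r^{-1/4}|D_1\chi|^2-r^{-1/2}\nabla^ar\,\nabla_a|\chi|^2+O\big(r^{-5/4}|\chi||D_1\chi|+r^{-2}|\chi||D\chi|\big).
\end{equation}

\paragraph{Step 2. Cancellation of the quartic terms.}
Let $H:=\nabla^2r$. Since $\nabla_a\mu=2\sqrt\mu\,H_{a1}$, the symmetric part of $\mu\nabla_an_b$ is diagonal in the frame $(e_0,e_1)$, with entries $H_{00}$ and $-H_{11}$. By \eqref{hess},
\[
H_{00}=-K-\tfrac r2|D\phi|^2,\qquad H_{11}=K-\tfrac r2|D\phi|^2.
\]
Also $2T_{00}=|D\chi|^2+m^2|\chi|^2$ and $2T_{11}=|D\chi|^2-m^2|\chi|^2$. Using \eqref{Ksplit}, we find
\begin{align*}
\mu T^{ab}\nabla_an_b&=-K|D\chi|^2-\tfrac12m^2r|\chi|^2|D\phi|^2\\
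&=-K_0|D\chi|^2+\tfrac12m^2r\big(|\phi|^2|D\chi|^2-|\chi|^2|D\phi|^2\big).
\end{align*}
Now $\chi$ is the product of $\phi$ and a positive function of $r$. Let $\beta=O(r^{-1/4})$ be the logarithmic $e_1$--derivative of this function. The terms with $D_0$ in the last bracket cancel, and the bracket equals
\[
|\phi|^2\big(2\beta\Re(\bar\chi D_1\chi)-\beta^2|\chi|^2\big).
\]
Dropping the negative term, we obtain
\begin{equation}\label{deform}
T^{ab}\nabla_an_b\leq Cr^{-2}|D\chi|^2+Cr^{-5/4}|\chi||D_1\chi|.
\end{equation}

\paragraph{Step 3. The current.}
For a small $c_0>0$, set
\[
P_a:=2T_{ab}n^b+r^{-1/2}|\chi|^2\nabla_ar+c_0r^{-3/2}\Re(\bar\chi D_a\chi).
\]
Since $K\leq K_0$ and $\mu\geq\frac12$, the divergence of the second term is at most
\[
r^{-1/2}\nabla^ar\,\nabla_a|\chi|^2-\tfrac14r^{-3/2}|\chi|^2+Cr^{-2}|\chi|^2.
\]
By \eqref{conj}, the divergence of the third term is at most $c_0r^{-3/2}(-|D_0\chi|^2+C|D_1\chi|^2+C|\chi|^2)$. We add these bounds to \eqref{divT} and twice \eqref{deform}. We estimate $Cr^{-5/4}|\chi||D_1\chi|$ by $r^{-1/4}|D_1\chi|^2+C^2r^{-9/4}|\chi|^2$. Choosing $c_0$ small and then $R$ large, we get
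\[
\nabla^aP_a\leq-cr^{-3/2}\big(|\chi|^2+|D\chi|^2\big)\qquad\text{for }r\geq R,
\]
with $c>0$.

Apply the divergence theorem on $\DD\cap\{v\in I,\ r\geq R\}$. Here
\[
L=\frac\la{\sqrt\mu}(e_0+e_1),\qquad\pr_\rho=\frac\nu{\sqrt\mu}(e_1-e_0),\qquad\la\simeq\nu\simeq\mu\simeq1.
\]
The flux of $P$ through a null segment involves only $\chi$ and its derivative along the segment. So by \eqref{mass}, the fluxes through $\{v=v_0\}$, $\{v=v_1\}$ and $C$ are $O(M_0)$. The flux through $\{r=R\}$ is $O(1+\FF_\HH(I))$ by Proposition~\ref{strong}. Finally,
\[
e^{-3r^{3/4}}\big(|\psi|^2+|\pr_r\psi|^2\big)\les r^{-3/2}\big(|\chi|^2+|D\chi|^2\big),
\]
and the proposition follows.
\end{proof}

\subsection{Estimates for the horizon flux}
We pass to the coordinates $(v,x)$ on $\DD$, where $x:=r-r_\HH(v)\geq0$. Then $\pr_x=\pr_r$ and $L=\pr_v+F\pr_x$, with $F:=\la-\la_\HH$. Since $D^aD_a=2\pr_\rho D_L-iqQ/r^2$, equation \eqref{wave} becomes
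\begin{equation}\label{wavex}
\pr_x\big(\pr_v\psi+F\pr_x\psi+iqA\psi\big)=\mathcal V\psi,\qquad\mathcal V:=\frac1{2\nu}\Big(m^2+\frac{2K}r+\frac{iqQ}{r^2}\Big).
\end{equation}
Both $F$ and $A$ vanish at $x=0$, and $\pr_xF=K/\nu$, $\pr_xA=Q/(\nu r^2)$. So by \eqref{close} and Lemma~\ref{far}, the coefficients
\begin{equation}\label{coef}
\frac F{\min(x,1)},\qquad\frac A{\min(x,1)},\qquad\mathcal V
\end{equation}
are uniformly bounded for $v\in I$. On bounded sets of $x$, they differ by $o(1)$ from their values for the profile \eqref{RNprofile}.

\begin{lem}\label{test}
The equation $\pr_x(F_*\pr_x\omega)-iqA_*\pr_x\omega-\mathcal V_*\omega=0$ has a solution on $(0,\infty)$ such that, for some $c>0$,
\[
\lim_{x\to0}F_*\pr_x\omega=-1,\qquad|\omega|\les(1+|\log x|)e^{-cx},\qquad\min(x,1)|\pr_x\omega|\les e^{-cx}.
\]
\end{lem}
\begin{proof}
In this proof $r=r_++x$ and $\mu=\mu_{RN}(r)$. Put $\omega=e^{i\theta}\zeta$, where $\theta(0)=0$ and $\pr_x\theta=q\nu_0A_*/\mu$ is bounded. In the variable $z\in\mathbb R$ defined by $dz=dx/\mu$, the equation becomes
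\[
\pr_z^2\zeta=\mu\Big(m^2-\frac{q^2Q_0^2}{r_+^2}\,\frac{r-r_+}{r-r_-}+\frac{\pr_r\mu}r\Big)\zeta.
\]
We have $\pr_r\mu>0$ and $|qQ_0|<mr_+$. So the potential is positive, has a positive limit as $z\to\infty$, and decays exponentially as $z\to-\infty$. Let $\zeta$ be a positive solution that decays exponentially as $z\to\infty$. It is convex and decreasing. Hence $\pr_z\zeta$ has a nonzero limit as $z\to-\infty$, and this limit is finite by the decay of the potential. Since $|z|\simeq|\log x|$ near $x=0$, a multiple of $\zeta$ has the required properties.
\end{proof}

\begin{prop}\label{hflux}
If $\eta$ is small and $I$ is admissible, then $\FF_\HH(I)\les1$.
\end{prop}
\begin{proof}
On $C$ we have $Lr=\mu/(2\nu)\gtrsim1$ for large $v$. So there is $c_1>0$ such that $\DD$ contains $\{0\leq x\leq2c_1v\}$ for large $v$. Choose a smooth cutoff $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and set
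\[
\tilde\omega:=\vartheta\Big(\frac x{c_1v}\Big)\omega,\qquad\Theta(v):=\int_0^\infty\tilde\omega\,\pr_x\psi\,dx.
\]
The function $\omega$ decays exponentially, while the weight in $\EE$ decays subexponentially. Hence $|\Theta|\les\EE^{1/2}$.

Multiply \eqref{wavex} by $\tilde\omega$ and integrate by parts. There is no boundary term at $x=0$, because $F$ and $A$ are $O(x)$. By Lemma~\ref{far}, the terms in which the cutoff is differentiated are $O(e^{-c_2v})$ for some $c_2>0$. We obtain
\[
\pr_v\Theta=\int_0^\infty\Big(\pr_x\tilde\omega\,\big(F\pr_x\psi+iqA\psi\big)+\mathcal V\tilde\omega\psi\Big)dx+O(e^{-c_2v}).
\]
Replacing $(F,A,\mathcal V)$ by $(F_*,A_*,\mathcal V_*)$ changes the integral by $o(1)\EE^{1/2}$. Indeed, on $\{x\leq x_0\}$ the coefficients \eqref{coef} converge. On $\{x\geq x_0\}$ they are bounded, and Cauchy--Schwarz gives $\EE^{1/2}$ times a constant that tends to zero as $x_0\to\infty$. After this replacement, we integrate by parts once more and use Lemma~\ref{test}. This gives
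\begin{equation}\label{Green}
\psi_\HH=\pr_v\Theta+o(1)\EE^{1/2}+O(e^{-c_2v}).
\end{equation}

Multiply \eqref{Green} by $\overline{\psi_\HH}$ and integrate by parts over $I$. The boundary terms are bounded. Moreover, $\pr_v\psi_\HH=\xi+\la_\HH\phi_\HH$ belongs to $L^2(0,\infty)$ by Theorem~\ref{M1}. So Proposition~\ref{bulk} gives
\[
\FF_\HH(I)\les\big(1+\FF_\HH(I)\big)^{1/2}+o(1)\big(1+\FF_\HH(I)\big).
\]
Since $\FF_\HH(I)$ is finite, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{M4}}
Fix $\eta$ as in Proposition~\ref{hflux}. By \eqref{onH}, every admissible interval $[v_0,v_1]$ satisfies
\[
|Q_\HH(v_1)-Q_\HH(v_0)|\leq C\|\xi\|_{L^2(v_0,\infty)}.
\]
Since $Q_0$ is a limit point, we can choose $v_0\geq1/\eta$ such that both the right-hand side and $|Q_\HH(v_0)-Q_0|$ are at most $\eta/4$. By continuity, $[v_0,v_1]$ is then admissible for every $v_1$. Hence $\phi_\HH\in L^2$ and $\pr_vQ_\HH\in L^1$, so $Q_\HH\to Q_0$. It follows that for every $\eta$, all sufficiently late intervals are $\eta$--admissible. Proposition~\ref{strong} now gives \eqref{ILED}. This proves Theorem~\ref{M4}.

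\section{Conclusions in the black hole interior}\label{sec8}
We prove Theorem~\ref{intro2}. Assume that $0<|Q_\infty|<r_+$, so that $r_->0$.

\subsection{Data near the inner radius}
Let $\sigma>0$ be small. By Theorem~\ref{mainth}, for large $v$ the level set $\Gamma:=\{r=r_-+\sigma\}$ is a spacelike curve. Along it,
\[
\mu\to\mu_{RN}(r_-+\sigma)\simeq-\sigma,\qquad 2K\to\pr_r\mu_{RN}(r_-+\sigma).
\]
Choose null coordinates $(U,V)$, with $V$ a function of $v$, such that $\pr_Vr=-\sigma$ and $U+V=0$ on $\Gamma$. Then also $\pr_Ur=-\sigma$ on $\Gamma$, and $dV/dv=|\la|/\sigma\simeq1$. Write $g=-\Om^2dU\,dV$. The equations of Section~\ref{sec2} become
\begin{align}
\pr_U(r\pr_Vr)&=-\tfrac14\Om^2S,\qquad\quad\pr_V\big(\Om^{-2}\pr_Vr\big)=-r\Om^{-2}|D_V\phi|^2,\label{dn1}\\
\pr_U\pr_V\log(r\Om^2)&=-2\Re(D_U\phi\overline{D_V\phi})+\frac{\Om^2}{4r^2}\Big(1-\frac{3Q^2}{r^2}+m^2r^2|\phi|^2\Big),\label{dn2}\\
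D_U(rD_V\phi)&=-\pr_Vr\,D_U\phi-\tfrac14\Om^2\Big(m^2r+\frac{iqQ}r\Big)\phi,\qquad\pr_VQ=qr^2\Im(\bar\phi D_V\phi).\label{dn3}
\end{align}
They also hold with $U$ and $V$ exchanged and $Q$ replaced by $-Q$.

On $\Gamma$ we have $\Om^2=4\sigma^2/|\mu|\simeq\sigma$. Since $\pr_Vr$ is constant along $\Gamma$, we also have $\pr_V^2r=\pr_U\pr_Vr=-\Om^2K/2$ there. So \eqref{dn1} gives $\pr_V\log\Om^2\leq2\sigma K/|\mu|$, and the right-hand side tends to $-1+O(\sigma)$. The same holds for $\pr_U$. Thus, for small $\sigma$ and large $V$,
\begin{equation}\label{blue}
\pr_V\log(r\Om^2)\leq-\tfrac78,\qquad\pr_U\log(r\Om^2)\leq-\tfrac78\qquad\text{on }\Gamma.
\end{equation}

By \eqref{ILED}, there is a positive square integrable function $b(V)$ that bounds $|\phi|+|D_U\phi|+|D_V\phi|$ at the point $(-V,V)$ of $\Gamma$. Given $0<\ep\leq\sigma$, choose $V_0$ so that
\[
\|b\|_{L^2(V_0,\infty)}+\sup_{\Gamma\cap\{V\geq V_0\}}\big(|\phi|+|Q-Q_\infty|\big)\leq\ep.
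\]
With $\langle s\rangle:=(1+s^2)^{1/2}$, define the envelope
\[
a(V)^2:=\int_{V_0}^\infty\langle V-V'\rangle^{-2}b(V')^2dV'.
\]
Then $0<a\leq\ep$, $\|a\|_{L^2}\les\ep$, and $a(V')\les\langle V-V'\rangle a(V)$. From now on, implicit constants are independent of $\sigma$ and $\ep$.

\subsection{Existence of the Cauchy horizon}
Set $\ell:=U+V$ and $\mathcal B:=\{U\leq-V_0,\ \ell\geq0\}$.
\begin{prop}\label{CH}
If $\sigma$ is small, then $\mathcal B\subset\QQ$, and on $\mathcal B$
\[
|r-r_-|\les\sigma,\qquad\Om^2\les\sigma e^{-\ell/2},\qquad|\pr_Vr|\les\sigma e^{-\ell/2}+a(V)^2.
\]
\end{prop}
\begin{proof}
For $p=(U,V)\in\mathcal B$, let $\Delta(p)$ be the past of $p$ in $\mathcal B$. It is a triangle whose base is the part $-U\leq V'\leq V$ of $\Gamma$. We assume on such a triangle that
\begin{equation}\label{boot}
\begin{gathered}
r\geq\tfrac12r_-,\qquad|\phi|+|Q-Q_\infty|\leq1+\ell,\qquad\Om^2\leq\sqrt\sigma\,e^{-\ell/2},\\
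|\pr_Vr|\leq\sqrt\sigma\,e^{-\ell/4}+\ep^{-1}a(V)^2,\qquad|\pr_Ur|\leq\sqrt\sigma\,e^{-\ell/4}+\ep^{-1}a(-U)^2.
\end{gathered}
\end{equation}
These bounds hold strictly on $\Gamma$. By \eqref{dn1}, $r$ decreases in both null directions, so $r\leq r_-+\sigma$. By continuity and Proposition~\ref{extension}, it suffices to improve \eqref{boot} and to derive the stated bounds from it.

\paragraph{Step 1. The strong fluxes.}
With suprema taken over $\Delta(p)$, define
\[
\GG(p):=\int_{-U}^V\sup_{U'}|D_V\phi|\,dV'+\int_{-V}^U\sup_{V'}|D_U\phi|\,dU'.
\]
Integrate \eqref{dn3} from $\Gamma$. In the last term, bound $|\phi|$ by $b$ plus the integral of $|D_U\phi|$, and use Fubini's theorem. This gives
\begin{equation}\label{DV}
|D_V\phi|(U',V')\les b(V')+\int_{-V'}^{U'}\Big(\sqrt\sigma\,e^{-(U''+V')/4}+\ep^{-1}a(V')^2\Big)|D_U\phi|(U'',V')\,dU''.
\end{equation}
Take the supremum in $U'$, integrate in $V'$, and add the symmetric estimate. We find
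\[
\GG(p)\les\int_{-U}^Vb+(\sqrt\sigma+\ep)\,\GG(p).
\]
Absorbing the last term and using Cauchy--Schwarz, we obtain
\begin{equation}\label{Gest}
\GG(p)\les\min\big\{\ep\sqrt\ell,\ \langle\ell\rangle^{3/2}a(V),\ \langle\ell\rangle^{3/2}a(-U)\big\}.
\end{equation}
Hence $|\phi|\les\ep(1+\sqrt\ell)$ and $|Q-Q_\infty|\les\ep(1+\ell)$. This improves the second bound in \eqref{boot}.

\paragraph{Step 2. The null lapse.}
The integral of $|D_U\phi||D_V\phi|$ over $\Delta(p)$ is at most $\GG(p)^2$. The integral in $U$ of the other term in \eqref{dn2} is $O(\sqrt\sigma)$. We integrate \eqref{dn2} first in $U$ from $\Gamma$ and then in $V$. By \eqref{blue}, we get
\begin{equation}\label{ratio}
\Om^2(U,V)\les\Om^2(U,V')\exp\Big(-\tfrac34(V-V')+2\GG(p)^2\Big),\qquad-U\leq V'\leq V.
\end{equation}
Take $V'=-U$ and use $\GG(p)^2\les\ep^2\ell$. This gives $\Om^2\les\sigma e^{-\ell/2}$.

\paragraph{Step 3. The area radius.}
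Set $\ell_*(V):=8\log(1/a(V))$. Suppose first that $\ell\leq\ell_*(V)$. Then $\GG(p)\les1$ by \eqref{Gest}. We claim that
\[
|D_V\phi|(U,V')\les b(V')+a(V'),\qquad-U\leq V'\leq V.
\]
Indeed, the term with $\ep^{-1}a^2$ in \eqref{DV} is at most $a(V')\GG(p)$. For the exponential term, \eqref{Gest} bounds the integral of $|D_U\phi|$ over $\{U''+V'\leq k\}$ by $Ck^{3/2}a(V')$ for each integer $k\geq1$. Summing against $e^{-k/4}$ proves the claim.

Now integrate the second equation in \eqref{dn1} from $\Gamma$, and use \eqref{ratio}. We obtain
\[
|\pr_Vr|(p)\les\sigma e^{-3\ell/4}+\int_{-U}^Ve^{-\frac34(V-V')}\big(b^2+a^2\big)(V')\,dV'\les\sigma e^{-3\ell/4}+a(V)^2.
\]
If $\ell\geq\ell_*(V)$, we instead integrate the first equation in \eqref{dn1} from the point where $\ell=\ell_*(V)$. This gives
\[
|\pr_Vr|(p)\les a(V)^2+\int_{\ell_*(V)}^\infty(1+s)^2e^{-s/2}ds\les a(V)^2.
\]
The estimate for $\pr_Ur$ is symmetric. Finally, integration in $V$ gives $|r-r_-|\les\sigma+\ep^2$. All the bounds in \eqref{boot} are now improved.
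\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro2}]
By Theorem~\ref{M2}(2) and \eqref{rays}, the outgoing rays that meet $\Gamma\cap\{V\geq V_0\}$ are those with $0<u\leq u_1$, for some $u_1>0$. Also, $V\to\infty$ corresponds to $\underline u\to\infty$. So Proposition~\ref{CH} gives $[0,u_1]\times[0,\infty)\subset\QQ$.

The affine length of each such ray to the future of $\Gamma$ is proportional to $\int\Om^2dV$, which is finite. The bound for $\pr_Vr$ shows that $r$ converges as $V\to\infty$, locally uniformly in $U$. Thus $r_{CH}$ is continuous, and $|r_{CH}-r_-|\les\sigma$ on $(0,u_1]$. Since $\sigma$ can be taken arbitrarily small by decreasing $u_1$, we conclude that $r_{CH}(u)\to r_-$ as $u\to0$.
\end{proof}

\end{document}
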